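\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Gri}{\mathfrak{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conf}[4]{\langle #1\mid #2,\,#3\rangle_{#4}}

\title{Torsion and intermediate growth \\
in automorphism groups of full shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finitely generated group of bounded automata
embeds into the automorphism group of any non-trivial mixing shift of
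finite type, and into the Brin--Thompson group $2V$.
In particular these groups contain Grigorchuk's group,
so they have infinite finitely generated torsion subgroups
and subgroups of intermediate growth.
We also prove that $2V$ contains R\"over's finitely presented simple group.
\end{abstract}

\section{Introduction}

This paper is concerned with finitely generated subgroups of
automorphism groups of shifts of finite type.
For a finite set $\cB$, the full shift over $\cB$ is
the space $\cB^\Z$ together with the left shift.
A shift of finite type is a subsystem $X$ obtained by
forbidding finitely many words.
We write $\Aut(X)$ for the group of homeomorphisms of $X$
commuting with the shift.
Its elements are the reversible cellular automata on $X$ \cite{Hed}.
Suppose that $X$ is mixing and non-trivial, that is, not a single point.
M. Boyle, D. Lind and D. Rudolph \cite{BLR} showed that
$\Aut(X)$ is residually finite,
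that it contains all finite groups and a non-abelian free group,
and that its finitely generated subgroups have solvable word problem.
K. H. Kim and F. W. Roush \cite{KR} proved that
$\Aut(\cB^\Z)$ embeds into $\Aut(X)$ for every finite set $\cB$.
More recently, it was found that $\Aut(X)$
violates the Tits alternative \cite{Salo}
and has a distorted element of infinite order \cite{CS}.
To our knowledge, the problems of Burnside and Milnor
have remained open for these groups.
They ask whether every finitely generated torsion subgroup is finite,
and whether every finitely generated subgroup has
polynomial or exponential growth.

The same two questions arise for the Brin--Thompson group $2V$ \cite{Brin}.
It consists of the homeomorphisms of $\{0,1\}^\N\times\{0,1\}^\N$
which are locally prefix replacements
$(u\xi,v\eta)\mapsto(u'\xi,v'\eta)$, where $u,v,u',v'$ are finite words.
C. R\"over \cite{Rov} proved that
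finitely generated torsion subgroups of Thompson's group $V$ are finite.
The group $2V$ is known to be more complicated than $V$,
because it can simulate reversible Turing machines \cite{BB,BKS}.

A related construction appears in H. Matui's work \cite{Mat}
on the growth of topological full groups.
For an odometer, he showed that all finitely generated subgroups of
the topological full group have polynomial growth.
Any other Cantor minimal system has a clopen set
whose translates are linearly independent mod $2$,
and he obtained a lamplighter group from the involutions
which exchange such clopen sets with parallel copies of them.
Thus one gains large groups by passing from an equicontinuous system
to a symbolic one, in which more sets are clopen.
N. Matte Bon \cite{MB} embedded Grigorchuk's group into
a topological full group by involutions of this kind,
after replacing the boundary of the binary tree
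with a minimal subshift (see also \cite{Vor}).
R. Grigorchuk and Y. Vorobets \cite{GV} have since found
a group of intermediate growth in the topological full groups of
the Thue--Morse and period doubling subshifts.
These are the closest earlier results.
They do not apply to full shifts,
because an infinite minimal subshift is not sofic:
a cellular automaton cannot check that its input is a legal sequence.

Our construction is similar, with a different symbolic model.
A vertex of a rooted tree is folded onto two stacks,
in such a way that the sets exchanged by the generators
are recognized from the tops of the stacks (Lemma \ref{sheets}),
and everything below the tops is legal.
The back-and-forth use of the two stacks was suggested by
the aperiodic Turing machines of \cite{Hoo,COT}.
In Section 2 we explain how groups acting on pairs of stacks embed
into $\Aut(\cB^\Z)$ and $2V$.
In Section 3 we show that $\Aut(X)$ and $2V$ contain
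every finitely generated group of bounded automata (Theorem \ref{main}).
This answers both questions negatively, for both groups
(Corollary \ref{burnside}).
Matui's lamplighter argument then provides a subgroup
whose growth is exactly $\exp(n^\alpha)$, with $\alpha\approx0.7674$
(Theorem \ref{lamp} and Corollary \ref{exact}).
Finally we embed R\"over's simple group into $2V$ (Corollary \ref{rover}).
Our method does not decide whether
$\Aut(X)$ contains the discrete Heisenberg group.

\section{Groups acting on pairs of stacks}

In this section we introduce a class of permutation groups
and embed its members into $2V$ and into automorphism groups of full shifts.
Both embeddings adapt known simulations of Turing machines
\cite{KO,BKS,BB}.
It is important for us that the stacks are allowed to be finite.

For a finite set $\Sigma$, let $\Sigma^*$ be the set of finite words over it.
The empty word is $\emptyset$, and $\lvert w\rvert$ is the length of $w$.
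We put $\Z_m=\Z/m\Z$.
When a group $G$ acts on a set $Y$,
we write $H\wr_YG$ for $(\bigoplus_YH)\rtimes G$.

Let $Q$ and $\Sigma$ be finite sets with at least two elements each.
A configuration is an element $z=(q,u,v)$ of
\[
\cC=Q\times\Sigma^*\times\Sigma^*.
\]
We call $q$ the state, $u$ the left stack and $v$ the right stack.
The first letter of a stack is its top.
For $L\in\N$, let $z^{(L)}$ be the configuration obtained by
deleting all letters after the first $L$ from each stack.
A subset $D\subset\cC$ is \emph{local} if, for some $L$,
the conditions $z\in D$ and $z^{(L)}\in D$ are equivalent.
A map $f:D\to\cC$ on such a set is \emph{local} if $L$ can be chosen so that
$f(z)$ is always obtained from $f(z^{(L)})$ by appending the deleted letters
to the stacks they came from.
We then call $L$ a radius of $f$.
Any larger integer is also a radius.

Local subsets form a Boolean algebra,
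and their preimages under local maps are local.
A composition of local maps is local, the sum of the radii being a radius.
A map glued from finitely many local maps with disjoint domains is local.
Hence the permutations $f$ of $\cC$ for which $f$ and $f^{-1}$ are local
form a group, which we denote by $\cL$.

A weight is a function $\omega:Q\sq\relax\Sigma\to\{1,2,\dots\}$,
where $Q\sq\relax\Sigma$ is the disjoint union.
The weight of a configuration is
the sum of the weights of its state and of all its letters.
Let $\cL_\omega\subset\cL$ be the subgroup of weight-preserving elements.
We say that a group is \emph{realizable}
if it embeds into $\cL_\omega$ for some $Q$, $\Sigma$ and $\omega$.

\begin{proposition}\label{embed}
A realizable group embeds into $2V$,
and into $\Aut(X)$ for every non-trivial mixing shift of finite type $X$.
\end{proposition}
\begin{proof}
Let $\Sigma_1=\Sigma\sqcup\{\#\}$ and
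$K=Q\times\Sigma_1^\N\times\Sigma_1^\N$.
Choose complete binary prefix codes for $Q$ and for $\Sigma_1$,
and write the code of the state in front of the code of the left sequence.
This identifies $K$ with $\{0,1\}^\N\times\{0,1\}^\N$.
For $f\in\cL$ of radius $L$, define $\tilde f:K\to K$ as follows.
From each of the two sequences
take the longest prefix of length at most $L$ not containing $\#$,
apply $f$ to the state and these prefixes, and keep the rest.
Then $\tilde f$ is locally a prefix replacement.
If $f(q,u,v)=(q',u',v')$, then
\[
\tilde f(q,u\#\xi,v\#\eta)=(q',u'\#\xi,v'\#\eta)
\]
for all $\xi,\eta\in\Sigma_1^\N$.
Points of this form are dense in $K$.
Therefore $f\mapsto\tilde f$ is an injective homomorphism $\cL\to2V$.

By the theorem of Kim and Roush quoted in the introduction,
it remains to embed $\cL_\omega$ into $\Aut(\cB^\Z)$ for one finite set $\cB$.
For $q\in Q$ take a word $H_q$ of length $\omega(q)$,
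and for $s\in\Sigma$ take two words $L_s$ and $R_s$ of length $\omega(s)$,
in such a way that no letter is used twice in the whole collection.
Let $\cB$ be the set of these letters.
We call the words $H_q$, $L_s$ and $R_s$
head tiles, left tiles and right tiles, respectively.
A configuration $(q,u_1\dots u_m,v_1\dots v_n)$ is represented by the word
\[
L_{u_m}\dots L_{u_1}H_qR_{v_1}\dots R_{v_n},
\]
whose length is the weight of the configuration.

In a point $\theta\in\cB^\Z$,
two occurrences of tiles are either equal or disjoint,
because a letter determines its tile and its position in that tile.
A \emph{zone} of $\theta$ is an interval consisting of a head tile,
the maximal run of left tiles immediately to its left,
and the maximal run of right tiles immediately to its right.
These runs may be empty or infinite.
Distinct zones are disjoint.
Let $f\in\cL_\omega$ have radius $L$.
In each zone, take the head tile and the nearest $L$ tiles on each side
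(all of them if there are fewer).
They represent a configuration $z$,
and we overwrite them with the word representing $f(z)$,
which has the same length.
This defines a continuous map $F_f:\cB^\Z\to\cB^\Z$ commuting with the shift.
Since $f$ is local,
a finite zone representing $z$ is turned into the word representing $f(z)$.

We claim that $F_f(\theta)$ has the same zones as $\theta$.
Each zone $I$ of $\theta$ is still filled by
left tiles, one head tile and right tiles, in this order,
and the letters outside the zones are unchanged.
So every head tile of $F_f(\theta)$ lies in such an interval $I$,
and its zone contains $I$.
Consider a tile of $F_f(\theta)$ immediately to the right of $I$.
If it meets another zone of $\theta$,
then it is the leftmost tile of that interval, hence not a right tile.
Otherwise it was already present in $\theta$,
and it is not a right tile by the maximality of $I$.
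The left end of $I$ is treated in the same way, and the claim follows.

Consequently $F_f(F_g(\theta))=F_{fg}(\theta)$
whenever all zones of $\theta$ are finite.
Such points are dense,
since any word can be extended by head tiles in both directions.
Thus $f\mapsto F_f$ is a homomorphism from $\cL_\omega$ to $\Aut(\cB^\Z)$.
It is injective, because the word representing any given configuration
becomes a zone when it is placed between two head tiles.
\end{proof}

The second part of the next lemma is
the argument of \cite[Theorem 2.4]{Mat} in the present setting.
For $V\subset\cC$, we let $1_V:\cC\to\Z_2$ be its characteristic function.

\begin{lemma}\label{wreath}
Let $G$ be a subgroup of $\cL_\omega$.
\begin{enumerate}
\item For any finite set $Y$, the group $G\wr_Y\Sym(Y)$ is realizable.
\item Let $O\subset\cC$ be a local subset and
let $Z=\{g(O)\mid g\in G\}$.
If the functions $1_V$, $V\in Z$, are linearly independent over $\Z_2$,
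then $\Z_2\wr_ZG$ is realizable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1)
Replace $Q$ by $Y\times Q$, with a weight which ignores the first coordinate.
The set of configurations becomes $Y\times\cC$.
An element $(g_y)_y\in G^Y$ acts by $(y,z)\mapsto(y,g_y(z))$,
and $\Sym(Y)$ acts on the first coordinate.
This is a faithful action by weight-preserving local maps.

(2)
Take $Y=\Z_2$ and let $G$ act on the second coordinate of $\Z_2\times\cC$.
For a local subset $V\subset\cC$, put
\[
\tau_V(i,z)=(i+1_V(z),z).
\]
This is the local involution exchanging the two copies of $V$.
These involutions commute with each other,
and $g\tau_Vg^{-1}=\tau_{g(V)}$ for $g\in G$.
So they define a weight-preserving action of $\Z_2\wr_ZG$.
Suppose that $\tau_{V_1}\dots\tau_{V_n}g$ acts trivially,
where $V_1,\dots,V_n\in Z$ are distinct.
Looking at the second coordinate, we get $g=1$.
Looking at the first, we get $1_{V_1}+\dots+1_{V_n}=0$, and so $n=0$.
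\end{proof}

\section{Embeddings of automata groups}

Throughout this section,
$A$ is a finite set with at least two elements and $o\in A$ is a fixed letter.
We put $A'=A\setminus\{o\}$.

\subsection{Folding of words}

We encode a word $x_1x_2\dots x_n\in A^*$
by reading it backwards, from $x_n$ to $x_1$.
In doing so we cut it into single letters $o$
and pairs of letters, each pair being opened by a letter of $A'$.
A single letter $o$ is stored as a blank on the stack in use.
At each pair we put a marker on that stack and move to the other one.

Here is the precise definition. Let
\[
\Sigma=\{\square\}\sqcup(A'\times A),\qquad
Q=(A\sqcup\{*\})\times\{+,-\}.
\]
We call $\square$ the blank.
The other letters of $\Sigma$ are called markers and are written $[x,p]$.
The blank and the states $(*,\pm)$ have weight $1$.
The markers and the remaining states have weight $2$.
For $q\in A\sqcup\{*\}$ and $u,v\in\Sigma^*$, we write
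\[
\conf{q}{u}{v}{+}=((q,+),u,v),\qquad
\conf{q}{u}{v}{-}=((q,-),v,u).
\]
In both cases $u$ is called the active stack and $v$ the passive stack.
Let $\Omega\subset\cC$ be the set of all $\conf{q}{u}{v}{\eps}$ such that
\begin{itemize}
\item $v$ does not begin with a blank, and
\item if $q=*$, then $u$ does not begin with a blank either.
\end{itemize}
Let $R\subset\Omega$ consist of the elements with $q=*$ and $u=\emptyset$.
Both $\Omega$ and $R$ are local.
For $x\in A$, we define $\rho_x:\Omega\to\Omega$ by the following rules,
in which $p\in A$:
\begin{align}
\rho_o\conf{p}{u}{v}{\eps}&=\conf{p}{\square u}{v}{\eps},\label{r1}\\
\rho_x\conf{p}{u}{v}{\eps}&=\conf{*}{[x,p]u}{v}{\eps}
&&(x\in A'),\label{r2}\\
\rho_x\conf{*}{u}{v}{\eps}&=\conf{x}{v}{u}{-\eps}
&&(x\in A).\label{r3}
\end{align}
Note that \eqref{r3} changes only the state:
the left and right stacks stay where they are.
For $w=x_1\dots x_n\in A^*$,
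we put $\rho_w=\rho_{x_1}\circ\dots\circ\rho_{x_n}$.

\begin{lemma}\label{code}
\begin{enumerate}
\item Each $\rho_x$ is injective and raises the weight by one.
The set $\Omega$ is the disjoint union of $R$ and
the sets $\rho_x(\Omega)$, $x\in A$.
\item For every $w\in A^*$, the sets $\rho_w(\Omega)$ and $\rho_w(R)$ and
the maps $\rho_w$ and $\rho_w^{-1}$ are local.
\item The map $(w,r)\mapsto\rho_w(r)$ is a bijection
from $A^*\times R$ onto $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each of the three rules adds $1$ to the weight.
Let $z=\conf{q}{u}{v}{\eps}\in\Omega\setminus R$.
If $q\in A$ and $u$ begins with a blank,
then $z$ arises from \eqref{r1} only.
If $q\in A$ and $u$ does not begin with a blank,
then it arises from \eqref{r3} only, with $x=q$.
If $q=*$, then $u$ begins with a marker $[x,p]$,
and $z$ arises from \eqref{r2} only.
In each case the letter $x$ and the preimage are unique,
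and the preimage lies in $\Omega$.
No rule produces an element of $R$.
This proves (1).

The three cases are distinguished by the state and the tops of the stacks,
and undoing a rule changes only the state and at most one top letter.
Hence $\rho_x$, $\rho_x(\Omega)$ and $\rho_x^{-1}$ are local.
Taking compositions and preimages, we get (2).
Assertion (3) follows from (1) by induction on the weight.
\end{proof}

We use this bijection to divide $\Omega$ according to
the first letter different from $o$ and the letter after it.
For $x\in A'$ and $y\in A$, set
\begin{align*}
V_{x,y}&=\{\rho_{o^kxy}(z)\mid k\geq0,\ z\in\Omega\},\\
V_x&=\{\rho_{o^kx}(r)\mid k\geq0,\ r\in R\},\\
O&=\{\rho_{o^k}(r)\mid k\geq0,\ r\in R\}.
\end{align*}
These sets form a partition of $\Omega$.
The next lemma is the main point of the paper.
Although $k$ is unbounded,
the letters $x$ and $y$ can be read and changed at the tops of the stacks.

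\begin{lemma}\label{sheets}
\begin{enumerate}
\item The sets $V_{x,y}$, $V_x$ and $O$ are local.
\item For $x,x'\in A'$ and $y,y'\in A$, the bijections
\begin{align*}
V_{x,y}\to V_{x',y'},&\qquad\rho_{o^kxy}(z)\mapsto\rho_{o^kx'y'}(z),\\
V_x\to V_{x'},&\qquad\rho_{o^kx}(r)\mapsto\rho_{o^kx'}(r)
\end{align*}
are local.
\end{enumerate}
\end{lemma}
\begin{proof}
The elements with $k=0$ form the sets $\rho_{xy}(\Omega)$, $\rho_x(R)$ and $R$.
On them the bijections in question are
$\rho_{x'y'}\circ\rho_{xy}^{-1}$ and $\rho_{x'}\circ\rho_x^{-1}$.
All of these are local by Lemma \ref{code}.

The elements with $k\geq1$ form the local set $\rho_o(\Omega)$.
Let $x\in A'$ and $p\in A$. From \eqref{r1}--\eqref{r3} we compute
\begin{align}
\rho_{o^kxy}\conf{*}{u}{v}{\eps}
&=\conf{o}{\square^{k-1}u}{[x,y]v}{\eps}
&&(y\in A),\tag{a}\\
\rho_{o^kxo}\conf{p}{u}{v}{\eps}
&=\conf{o}{\square^{k-1}v}{[x,p]\square u}{-\eps},\tag{b}\\
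\rho_{o^kxy}\conf{p}{u}{v}{\eps}
&=\conf{x}{\square^kv}{[y,p]u}{-\eps}
&&(y\in A'),\tag{c}\\
\rho_{o^kx}\conf{*}{\emptyset}{v}{\eps}
&=\conf{x}{\square^kv}{\emptyset}{-\eps},\tag{d}\\
\rho_{o^k}\conf{*}{\emptyset}{v}{\eps}
&=\conf{o}{\square^{k-1}v}{\emptyset}{-\eps}.\tag{e}
\end{align}
By Lemma \ref{code} (3), every element of $\rho_o(\Omega)$
appears exactly once in this list.
Its type is determined by the state and
the first two letters of the passive stack.
Indeed, the passive stack is empty exactly in (d) and (e).
The first component of the state is $o$ exactly in (a), (b) and (e).
In (b) the second letter of the passive stack is a blank,
whereas in (a) it is not, since $v$ does not begin with a blank.
The letters $x$ and $y$, when present,
are also read from the state and the top of the passive stack.
This proves (1).

Now replace $(x,y)$ by $(x',y')$, keeping $k$, $p$, $u$, $v$ and $\eps$ fixed.
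An element of type (a) keeps its type, and only the marker $[x,y]$ changes.
An element of type (b) or (c) becomes one of type (b) if $y'=o$,
and one of type (c) otherwise.
The sign $-\eps$ is unchanged.
We have to rewrite the state,
to exchange the prefixes of the form $[x,p]\square$ or $[y,p]$
standing before $u$ in the passive stack,
and possibly to pass between $\square^{k-1}v$ and $\square^kv$.
The last operation adds or removes one blank at the top of the active stack,
and requires no knowledge of $k$.
For type (d), replacing $x$ by $x'$ changes only the state.
This proves (2).
\end{proof}

\subsection{Groups of bounded automata}

We regard $A^*$ as a rooted tree.
For an automorphism $g$ of it and $u\in A^*$,
the section $g|_u$ is the automorphism defined by $g(uw)=g(u)\,g|_u(w)$.
One calls $g$ a bounded automaton if it has finitely many distinct sections
and the number of $u\in A^n$ with $g|_u\neq1$
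is bounded independently of $n$ \cite{Sid}.
The bounded automata over $A$ form a group.

We recall the mother group $M(A)$ of \cite{BKN}.
It is generated by two finite groups of tree automorphisms.
The first is $\Sym(A)$, acting on the first letter of a word.
The second, denoted by $B$, consists of the automorphisms $\beta$ given by
\[
\beta(o^kxyw)=o^k\,\pi(x)\,\sigma_x(y)\,w,\qquad
\beta(o^kx)=o^k\,\pi(x),\qquad
\beta(o^k)=o^k
\]
for $k\geq0$, $x\in A'$, $y\in A$ and $w\in A^*$,
where $\pi\in\Sym(A')$ and $\sigma_x\in\Sym(A)$ are arbitrary.
Since $\beta|_o=\beta$ and $\beta|_x=\sigma_x$,
all sections of elements of $M(A)$ belong to $M(A)$.
L. Bartholdi, V. A. Kaimanovich and V. V. Nekrashevych
\cite[Theorem 3.3]{BKN} proved that
every finitely generated group of bounded automata embeds into
$M(A)\wr_Y\Sym(Y)$ for some finite sets $A$ and $Y$.

Let $M(A)$ act on $\cC$ by
\begin{equation}\label{action}
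g(\rho_w(r))=\rho_{g(w)}(r)\qquad(w\in A^*,\ r\in R),
\end{equation}
and trivially outside $\Omega$.
By Lemma \ref{code} (3), this is a well-defined faithful action.

\begin{proposition}\label{mother}
The action \eqref{action} embeds $M(A)$ into $\cL_\omega$.
\end{proposition}
\begin{proof}
The weight of $\rho_w(r)$ is $\lvert w\rvert$ plus the weight of $r$,
so it is preserved.
It suffices to check that the elements of $\Sym(A)$ and $B$ act by local maps.
An element $\sigma\in\Sym(A)$ fixes $R$ pointwise and
agrees with $\rho_{\sigma(x)}\circ\rho_x^{-1}$ on $\rho_x(\Omega)$.
It is local by Lemma \ref{code}.
An element $\beta\in B$ fixes $O$ pointwise.
It maps $V_x$ onto $V_{\pi(x)}$ and
$V_{x,y}$ onto $V_{\pi(x),\sigma_x(y)}$
by the bijections of Lemma \ref{sheets}, and so it is local as well.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a finitely generated group of bounded automata.
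Then $G$ embeds into $2V$,
and into $\Aut(X)$ for every non-trivial mixing shift of finite type $X$.
\end{theorem}
\begin{proof}
By Proposition \ref{mother} and Lemma \ref{wreath} (1),
the group $M(A)\wr_Y\Sym(Y)$ is realizable for all $A$ and $Y$.
By the theorem from \cite{BKN} stated above, $G$ is realizable.
Now apply Proposition \ref{embed}.
\end{proof}

For the best known examples, the theorem from \cite{BKN} is not needed.
Grigorchuk's group $\Gri$ acts on $\{0,1\}^*$.
It is generated by the automorphism $a$, which changes the first letter,
and by $b$, $c$ and $d$, where
\begin{align*}
b(0w)&=0\,a(w), & c(0w)&=0\,a(w), & d(0w)&=0\,w,\\
b(1w)&=1\,c(w), & c(1w)&=1\,d(w), & d(1w)&=1\,b(w).
\end{align*}
Each of $b$, $c$ and $d$ can change only the letter following the first $0$,
and whether it does so depends only on the position of that $0$ mod $3$.
Let $A=\{0,1\}^3$ and $o=111$.
On words cut into blocks of three letters,
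$a$ acts as an element of $\Sym(A)$, and $b,c,d$ act as elements of $B$.
Hence
\begin{equation}\label{grig}
\Gri\subset M(\{0,1\}^3).
\end{equation}
The group $\Gri$ is an infinite $2$-group \cite{G80}.
It has intermediate growth,
and it is amenable but not elementary amenable \cite{G84}.
For an odd prime $p$, the Gupta--Sidki group \cite{GS} is
an infinite $p$-group with two generators.
It acts on $\Z_p^*$, the tree of words over $\Z_p$,
and its defining generators lie in $\Sym(\Z_p)$ and $B$.
Thus we obtain the following.

\begin{corollary}\label{burnside}
Let $\Gamma$ be either $2V$ or the automorphism group of
a non-trivial mixing shift of finite type.
\begin{enumerate}
\item For every prime $p$,
$\Gamma$ contains an infinite finitely generated $p$-group.
\item $\Gamma$ contains a finitely generated group of intermediate growth.
In particular, it has an amenable subgroup which is not elementary amenable.
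\end{enumerate}
\end{corollary}

By Lemma \ref{sheets}, the tops of the stacks also reveal
whether the encoded word consists entirely of the letter $o$.
This supplies the set with independent translates
which is needed for a lamplighter group.
We let $M(A)$ act on $A^\N$ in the natural way.

\begin{theorem}\label{lamp}
Let $G$ be a subgroup of $M(A)$ and
let $Z\subset A^\N$ be the $G$-orbit of $o^\infty$.
Then $\Z_2\wr_ZG$ embeds into $2V$,
and into $\Aut(X)$ for every non-trivial mixing shift of finite type $X$.
\end{theorem}
\begin{proof}
For $\xi\in Z$, let $O_\xi$ be the set of all $\rho_w(r)$
such that $r\in R$ and $w$ is a prefix of $\xi$.
The set $O=O_{o^\infty}$ is local by Lemma \ref{sheets},
and $g(O_\xi)=O_{g(\xi)}$ for $g\in G$.
Let $\xi_1,\dots,\xi_m\in Z$ be distinct.
Choose a prefix $w$ of $\xi_1$ which is not a prefix of any other $\xi_i$,
and choose $r\in R$.
Then $\rho_w(r)$ belongs to $O_{\xi_1}$ and to no other $O_{\xi_i}$.
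It follows that $\xi\mapsto O_\xi$ identifies $Z$ with
the set of translates of $O$,
and that the functions $1_{O_\xi}$ are linearly independent over $\Z_2$.
The conclusion follows from
Lemma \ref{wreath} (2) and Proposition \ref{embed}.
\end{proof}

Let $\eta$ be the real root of $t^3+t^2+t-2$,
and put $\alpha=\log2/\log(2/\eta)$.
L. Bartholdi and A. Erschler \cite{BE} proved that
the growth function of $\Z_2\wr_Z\Gri$ is equivalent to $\exp(n^\alpha)$
when $Z$ is the orbit of $1^\infty$.
Together with \eqref{grig}, this gives the following.

\begin{corollary}\label{exact}
The group $2V$ and the automorphism group of
any non-trivial mixing shift of finite type
contain a finitely generated torsion group
whose growth function is equivalent to $\exp(n^\alpha)$.
\end{corollary}

\subsection{R\"over's group}

Elements of $2V$ need not preserve the weight,
so in $2V$ we can also change the length of the encoded word.
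For a non-empty finite set $Y$, let $V_Y(M(A))$ be the group of
homeomorphisms $g$ of $Y\times A^\N$ with the following property.
The space is a finite disjoint union of cylinders $\{y\}\times uA^\N$,
on each of which
\begin{equation}\label{cylinder}
g(y,u\xi)=(y',v\,h(\xi))
\end{equation}
for some $y'\in Y$, $v\in A^*$ and $h\in M(A)$.

\begin{theorem}\label{almost}
The group $V_Y(M(A))$ embeds into $2V$.
\end{theorem}
\begin{proof}
Let $\cC^\infty=Q\times\Sigma^\N\times\Sigma^\N$, and
let $\Omega^\infty\subset\cC^\infty$ be the clopen subset
defined by the same two conditions as $\Omega$.
A local map of radius $L$ acts on infinite stacks by
replacing the state and the prefixes of length $L$.
This is compatible with composition.
In particular the maps $\rho_x$ and the group $M(A)$ act on $\Omega^\infty$.
The proof of Lemma \ref{code} (1) shows that each $\rho_x$ is injective
and that $\Omega^\infty$ is the disjoint union of
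the non-empty clopen sets $\rho_x(\Omega^\infty)$.
By \eqref{action}, the equality
\begin{equation}\label{section}
h\circ\rho_x=\rho_{h(x)}\circ h|_x\qquad(h\in M(A),\ x\in A)
\end{equation}
holds on $\Omega$.
Both sides are local, so it holds on $\Omega^\infty$ too.

Given $g\in V_Y(M(A))$, we define $\hat g$ on $Y\times\Omega^\infty$ by
\[
\hat g(y,\rho_u(z))=(y',\rho_v(h(z)))\qquad(z\in\Omega^\infty)
\]
for each cylinder on which \eqref{cylinder} holds.
We let $\hat g$ be the identity on the rest of $Y\times\cC^\infty$.
The data $y'$, $v$ and $h$ are determined by $g$, $y$ and $u$,
and by \eqref{section} the map $\hat g$ does not change
when a cylinder is subdivided.
Hence $\hat g$ is well defined.
For two elements $g_1$ and $g_2$, we can subdivide so that
$g_2$ maps each cylinder onto one on which $g_1$ has the form \eqref{cylinder}.
This gives $\widehat{g_1g_2}=\hat g_1\hat g_2$.
If $g\neq1$, then $g$ maps some cylinder $\{y\}\times uA^\N$
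onto a cylinder $\{y'\}\times vA^\N$ disjoint from it,
as in \eqref{cylinder}.
The sets $\{y\}\times\rho_u(\Omega^\infty)$ and
$\{y'\}\times\rho_v(\Omega^\infty)$ are then disjoint,
and so $\hat g\neq1$.

By Lemma \ref{code} and Proposition \ref{mother},
$\hat g$ is locally a replacement of the state and of prefixes of the stacks.
After coding $Y\times Q$ and $\Sigma$ by complete binary prefix codes,
it becomes an element of $2V$.
\end{proof}

R\"over's group is the group of homeomorphisms of $\{0,1\}^\N$
which are locally of the form $u\xi\mapsto v\,h(\xi)$ with $h\in\Gri$.
It is finitely presented and simple \cite{Rov}.

\begin{corollary}\label{rover}
R\"over's group embeds into $2V$.
\end{corollary}
\begin{proof}
For an element $g$ of R\"over's group,
the difference $\lvert v\rvert-\lvert u\rvert$
is a locally constant function on $\{0,1\}^\N$,
and it is a cocycle under composition.
So the group acts faithfully on $\{0,1\}^\N\times\Z_3$ by
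\[
g(u\xi,i)=(v\,h(\xi),\ i+\lvert v\rvert-\lvert u\rvert).
\]
Let $A=\{0,1\}^3$, and let $Y$ be the set of binary words of length at most two.
We identify $\{0,1\}^\N\times\Z_3$ with $Y\times A^\N$ as follows.
Given $(\zeta,i)$ with $i\in\{0,1,2\}$,
split off the first $i$ letters of $\zeta$
and cut the rest into blocks of three.
Near any point $(\zeta,i)$ we may lengthen $u$
so that $\lvert u\rvert\equiv i$ mod $3$.
Then the second coordinate of the image is $\lvert v\rvert$ mod $3$.
Thus in both $u\xi$ and $v\,h(\xi)$ the tail begins at the start of a block.
By \eqref{grig}, $g$ has the form \eqref{cylinder} near $(\zeta,i)$.
Therefore R\"over's group embeds into $V_Y(M(A))$,
and Theorem \ref{almost} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BKS}
S. Barbieri, J. Kari and V. Salo,
\textit{The group of reversible Turing machines},
Lecture Notes in Comput. Sci. 9664, Springer, 2016, 49--62.
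\bibitem{BE}
L. Bartholdi and A. Erschler,
\textit{Growth of permutational extensions},
Invent. Math. 189 (2012), 431--455.
\bibitem{BKN}
L. Bartholdi, V. A. Kaimanovich and V. V. Nekrashevych,
\textit{On amenability of automata groups},
Duke Math. J. 154 (2010), 575--598.
\bibitem{BB}
J. Belk and C. Bleak,
\textit{Some undecidability results for asynchronous transducers
and the Brin--Thompson group $2V$},
Trans. Amer. Math. Soc. 369 (2017), 3157--3172.
\bibitem{BLR}
M. Boyle, D. Lind and D. Rudolph,
\textit{The automorphism group of a shift of finite type},
Trans. Amer. Math. Soc. 306 (1988), 71--114.
\bibitem{Brin}
M. G. Brin,
\textit{Higher dimensional Thompson groups},
Geom. Dedicata 108 (2004), 163--192.
\bibitem{CS}
A. Callard and V. Salo,
\textit{Distortion element in the automorphism group of a full shift},
Ergodic Theory Dynam. Systems 44 (2024), 1757--1817.
\bibitem{COT}
J. Cassaigne, N. Ollinger and R. Torres-Avil\'es,
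\textit{A small minimal aperiodic reversible Turing machine},
J. Comput. System Sci. 84 (2017), 288--301.
\bibitem{G80}
R. I. Grigorchuk,
\textit{On Burnside's problem on periodic groups},
Funct. Anal. Appl. 14 (1980), 41--43.
\bibitem{G84}
R. I. Grigorchuk,
\textit{Degrees of growth of finitely generated groups
and the theory of invariant means},
Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.
\bibitem{GV}
R. Grigorchuk and Y. Vorobets,
\textit{Thue--Morse sequence and groups of intermediate growth},
preprint.
arXiv:2605.30605
\bibitem{GS}
N. Gupta and S. Sidki,
\textit{On the Burnside problem for periodic groups},
Math. Z. 182 (1983), 385--388.
\bibitem{Hed}
G. A. Hedlund,
\textit{Endomorphisms and automorphisms of the shift dynamical system},
Math. Systems Theory 3 (1969), 320--375.
\bibitem{Hoo}
P. K. Hooper,
\textit{The undecidability of the Turing machine immortality problem},
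J. Symbolic Logic 31 (1966), 219--234.
\bibitem{KO}
J. Kari and N. Ollinger,
\textit{Periodicity and immortality in reversible computing},
Lecture Notes in Comput. Sci. 5162, Springer, 2008, 419--430.
\bibitem{KR}
K. H. Kim and F. W. Roush,
\textit{On the automorphism groups of subshifts},
Pure Math. Appl. Ser. B 1 (1990), 203--230.
\bibitem{MB}
N. Matte Bon,
\textit{Topological full groups of minimal subshifts
with subgroups of intermediate growth},
J. Mod. Dyn. 9 (2015), 67--80.
\bibitem{Mat}
H. Matui,
\textit{Some remarks on topological full groups of Cantor minimal systems II},
Ergodic Theory Dynam. Systems 33 (2013), 1542--1549.
arXiv:1111.3134
\bibitem{Rov}
C. E. R\"over,
\textit{Constructing finitely presented simple groups
that contain Grigorchuk groups},
J. Algebra 220 (1999), 284--313.
\bibitem{Salo}
V. Salo,
\textit{No Tits alternative for cellular automata},
Groups Geom. Dyn. 13 (2019), 1437--1455.
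\bibitem{Sid}
S. Sidki,
\textit{Automorphisms of one-rooted trees:
growth, circuit structure, and acyclicity},
J. Math. Sci. (New York) 100 (2000), 1925--1943.
\bibitem{Vor}
Y. Vorobets,
\textit{Notes on the Schreier graphs of the Grigorchuk group},
Contemp. Math. 567, Amer. Math. Soc., 2012, 221--248.
\end{thebibliography}
\end{document}
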